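\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\interior}{int}

\title[Finite quotients and field theories]{Finite quotients and the recognition of spheres by topological field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

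\begin{abstract}
For each $n\geq 4$ we construct a closed smooth $n$-manifold with infinite fundamental group that no topological quantum field theory, over any commutative ring, distinguishes from $S^n$. Thus field theories detect simple connectivity only in dimensions at most three. For $n\geq 5$ we find all manifolds indistinguishable from $S^n$, up to connected sum with a homotopy sphere: they are the homology spheres with no non-trivial finite covers. We also show that field theories do not determine the homotopy type of simply connected manifolds of dimension at least six. No unitarity or semisimplicity is assumed. The proofs combine surgery with the residual finiteness of finitely generated rings.
\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

A topological quantum field theory (TQFT) in the sense of Atiyah~\cite{Atiyah} assigns a number to each closed oriented $n$-manifold, and one would like to know how much of the manifold these numbers remember. The first test is the sphere: if every TQFT takes the same value on $M$ as on $S^n$, must $M$ be simply connected? For $n=2,3$ the answer is yes. Fundamental groups in these dimensions are residually finite, by geometrisation and~\cite{Hempel}, and the theories of Dijkgraaf--Witten~\cite{DW} count homomorphisms to finite groups.

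In higher dimensions, the question of which manifolds TQFTs can tell apart has mostly been studied under a hypothesis on the theory. Freedman, Kitaev, Nayak, Slingerland, Walker and Wang~\cite{FKNSWW} showed that unitary theories agree on $s$-cobordant $4$-manifolds. Answering a question of Freedman, Kreck--Teichner~\cite{KT} showed that unitary theories separate simply connected $5$-manifolds, but not manifolds of dimension at least five in general. Semisimple theories in even dimensions see only the stable diffeomorphism type~\cite{Reutter,RSP}, an upper bound which still allows them to see the whole fundamental group. Most recently, Novey~\cite{Novey} proved that `ordinary' theories, a class including the unitary and the once-extended ones, do not determine the homotopy type of $5$-manifolds, or of simply connected manifolds of dimension at least six. For arbitrary theories, Gripaios--Randal-Williams~\cite{GRW} proved that the Milnor sphere is not detected. That manifold is, however, homeomorphic to $S^7$.

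Here we answer the question above in all the remaining dimensions, with no hypothesis on the theory.

\begin{thmx}\label{thmx.sphere}
For every $n\geq 4$ there is a smooth homology $n$-sphere $\Sigma$ with infinite fundamental group such that $Z(M\cs\Sigma)=Z(M)$ for every $n$-dimensional field theory $Z$ and every non-empty bordism $M$.
\end{thmx}

By taking repeated connected sums, every closed connected manifold of dimension at least four shares all its TQFT invariants with manifolds having infinitely many different fundamental groups. From dimension five onwards we can say which manifolds behave like $\Sigma$.

\begin{thmx}\label{thmx.cobordism}
Let $n\geq 5$.
\begin{enumerate}[(1)]
\item Let $M_0$ and $M_1$ be connected $n$-dimensional bordisms which are homology cobordant relative to the boundary. If neither fundamental group has a non-trivial finite quotient, then $Z(M_0)=Z(M_1)$ for every field theory $Z$.
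\item Let $M$ be a closed connected $n$-manifold. There is a homotopy sphere $\Theta$ with $Z(M\cs\Theta)=Z(S^n)$ for every field theory $Z$ if and only if $M$ is a homology sphere and $\pi_1(M)$ has no non-trivial finite quotient.
\end{enumerate}
\end{thmx}

The same method applies to simply connected manifolds. Together with Theorem~\ref{thmx.sphere}, the next result removes the hypothesis `ordinary' from Novey's statements about homotopy type.

\begin{thmx}\label{thmx.simply}
For every $n\geq 6$ there are two closed simply connected $n$-manifolds which are not homotopy equivalent and on which every field theory agrees.
\end{thmx}

The idea of limiting an arbitrary TQFT by Mal'cev's theorem~\cite{Malcev} on residual finiteness comes from~\cite{GRW}, where it is applied to a mapping class group. We apply it to the fundamental group of the manifold itself. Our argument does not require this group to act on any hypersurface, which is what allows it to work in dimension four. We do not obtain a classification in that dimension, and we prove nothing new about exotic spheres.

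\begin{remark}\label{conventions}
The following conventions are in force throughout.
\begin{enumerate}[(i)]
\item Manifolds are smooth, compact and oriented. Bordisms are taken up to diffeomorphism relative to the boundary. We write $M^\circ$ for a closed manifold $M$ minus an open ball, regarded as a bordism $\emptyset\to S^{n-1}$, and $X_\gamma$ for the result of surgery on a framed sphere or link $\gamma\subset X$.
\item A \emph{field theory} is any functor $Z$ from the $n$-dimensional bordism category to finitely generated modules over a commutative ring $R$. We do not ask that $Z$ be monoidal. Every TQFT with values in $R$-modules or in super vector spaces is a field theory, because its state spaces are dualisable. The `only if' in Theorem~\ref{thmx.cobordism}(2) uses only complex TQFTs.
\item For bordisms with the same source and target, $X\approx X'$ means that $Z(X)=Z(X')$ for every field theory. If $Z$ is a field theory, then so are $Z(Y\sqcup -)$ and $Z(-\times F)$ for closed manifolds $Y$ and $F$ of the appropriate dimensions. Hence $\approx$ is preserved by gluing on a fixed bordism and by taking the product with a closed manifold.
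\end{enumerate}
\end{remark}

\section{From finite quotients to field theories}\label{sec.finite}

The \emph{finite residual} $\Res(G)$ of a group $G$ is the intersection of its finite index normal subgroups. Every homomorphism $G\to G'$ carries $\Res(G)$ into $\Res(G')$. The idea behind Theorems~\ref{thmx.sphere} and~\ref{thmx.cobordism} is that a field theory cannot tell when a surgery is rerouted along a loop in the finite residual. To prove this we write all the reroutings as composites of finitely many fixed bordisms, and then apply the following version of Mal'cev's argument.

\begin{lemma}\label{continuity}
Let $G$ be a group generated as a monoid by a finite set $S$. Let $A\colon Y_0\to N$, $B\colon N\to Y_1$ and $T_s\colon N\to N$, for $s\in S$, be bordisms. Suppose that
\[X(g)=B\circ T_{s_1}\circ\dots\circ T_{s_m}\circ A\]
depends only on the element $g=s_1\cdots s_m$ of $G$. If $Z(X(g))\neq Z(X(h))$ for a field theory $Z$, then there is a finite index normal subgroup $G_0$ of $G$ such that $X(g')\neq X(h')$ for all $g'\in G_0g$ and $h'\in G_0h$. In particular, $X(g)\approx X(1)$ for every $g\in\Res(G)$.
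\end{lemma}

\begin{proof}
Choose finite generating sets for the $R$-modules $Z(Y_0)$, $Z(N)$ and $Z(Y_1)$. Express the images of the generators under $Z(A)$, $Z(B)$ and the $Z(T_s)$ in terms of generators, and let $R_0\subset R$ be the subring generated by the finitely many coefficients used. Let $V_0$, $V$ and $V_1$ be the $R_0$-spans of the three generating sets. Our maps restrict to $R_0$-linear maps $V_0\to V$, $V\to V_1$ and $V\to V$.

For some generator $x\in V_0$, the element $y=Z(X(g))x-Z(X(h))x$ of $V_1$ is non-zero. Let $\mathfrak m$ be a maximal ideal of $R_0$ containing its annihilator. By Krull's intersection theorem there is a power $J$ of $\mathfrak m$ with $y\notin JV_1$. As $R_0$ is a finitely generated ring, $R_0/\mathfrak m$ is finite, and hence so are $R_0/J$ and $V/JV$.

Define $f\colon G\to V_1/JV_1$ by $f(u)=Z(X(u))x$, so that $f(g)\neq f(h)$. For $k=s_1\cdots s_m$, the translate $u\mapsto f(ku)$ is determined by the endomorphism of $V/JV$ induced by $Z(T_{s_1}\circ\dots\circ T_{s_m})$. So $f$ has only finitely many translates. The group $G$ permutes them, and we let $G_0$ be the kernel of this action. Then $f$ is constant on the cosets of $G_0$, which proves the first assertion. For the second, take $h=1$ and note that $1\in G_0g$ when $g\in\Res(G)$.
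\end{proof}

Now let $X\colon Y_0\to Y_1$ be a connected bordism of dimension $n\geq 4$. Let $H\subset\interior X$ be a compact submanifold of codimension zero, obtained from a submanifold $H_0$ by attaching a $1$-handle. Assume that $E=X-\interior H_0$ is connected, and base it at the centre of the handle. Fix a manifold $A$ with $\partial A=\partial H$. A \emph{rerouting} is an embedding $e\colon H\to\interior X$ which is the identity near $H_0$. We write $X[e]$ for the bordism obtained by removing $e(H)$ and using $e$ to glue in $A$.

\begin{lemma}\label{reroute}
For every $g\in\Res(\pi_1(E))$ there is a rerouting $e$ with $X[e]\approx X[\mathrm{id}]$ which, up to homotopy, inserts the loop $g$ into the core of the handle.
\end{lemma}

\begin{proof}
Let $\Fr(E)$ be the bundle of oriented frames of $E$. The core of the handle, with its product frame, is a path $\alpha_1\alpha_2$ in $\Fr(E)$, where $\alpha_1$ ends at the centre. The derivative of a rerouting $e$ carries this to a path with the same end points, whose homotopy class we call the \emph{class} of $e$.

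\smallskip
\noindent\textbf{Claim.} The bordism $X[e]$ depends only on the class of $e$.

\smallskip
\noindent\textbf{Proof of Claim.} Suppose that $e_0$ and $e_1$ have the same class. A homotopy between the two paths projects to a homotopy of arcs in $E$, which we may assume to be an isotopy since $n\geq4$. Extend it to an isotopy of reroutings from $e_0$ to some $e_1'$. Then $e_1'$ and $e_1$ have the same core, and their normal framings differ by a loop in $\SO(n-1)$ which is null-homotopic in $\SO(n)$. The map $\pi_1\SO(n-1)\to\pi_1\SO(n)$ is an isomorphism, so $e_1'$ is isotopic to $e_1$. The claim follows from isotopy extension.

\smallskip
Let $G=\pi_1(\Fr(E))$, based at the end of $\alpha_1$. This group is finitely generated, and it surjects onto $\pi_1(E)$ with kernel $\{1,z\}$ of order at most two. One of the lifts $\tilde g$ and $\tilde gz$ of $g$ lies in $\Res(G)$. Otherwise some finite index normal subgroup of $G$ would contain neither, and its image in $\pi_1(E)$ would omit $g$. We may therefore assume that $\tilde g\in\Res(G)$.

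Choose a finite set $S$ generating $G$ as a monoid. Enlarge $H$ to a submanifold $H'\subset\interior X$ by adding, for each $s\in S$, a thickened loop at the centre of the handle representing the image of $s$ in $\pi_1(E)$. Lift this loop to a loop $x_s$ in the frame bundle representing $s$. The manifold $H'$ is a regular neighbourhood of the union of $H_0$ with a graph. So by general position there is an embedding $e_s\colon H'\to H'$ which is the identity near $H_0$ and near the centre of the handle, and whose effect on homotopy classes of paths in $\Fr(H'-\interior H_0)$ is
\[\alpha_1\mapsto\alpha_1x_s,\qquad \alpha_2\mapsto\alpha_2,\qquad x_r\mapsto x_r\quad(r\in S).\]
The restriction of $e_{s_1}\circ\dots\circ e_{s_m}$ to $H$ is a rerouting of class $\alpha_1s_1\cdots s_m\alpha_2$.

Let $\kappa\colon H'\to\interior H'$ push in a collar, and put
\[A'=A\cup(H'-\interior\kappa(H)),\qquad T_s=H'-\interior\kappa e_s(H'),\qquad B=X-\interior H'.\]
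After adding a disjoint copy of $Y_0\times I$ to $A'$ and to each $T_s$, these are bordisms $Y_0\to N$, $N\to N$ and $N\to Y_1$, where $N=Y_0\sqcup\partial H'$. The composite $B\circ T_{s_1}\circ\dots\circ T_{s_m}\circ A'$ is obtained from $X$ by putting $A$ in place of the image of $H$ under $\kappa e_{s_1}\cdots\kappa e_{s_m}\kappa$. Since $\kappa$ is isotopic to the identity, the composite is $X[e_{s_1}\circ\dots\circ e_{s_m}]$. By the claim it depends only on $s_1\cdots s_m\in G$. Now apply Lemma~\ref{continuity} to $\tilde g$.
\end{proof}

We will use Lemma~\ref{reroute} for surgery on circles and on $2$-spheres.

\begin{corollary}\label{circles}
Let $\gamma$ be a framed circle through the base point of a connected bordism $X$ of dimension $n\geq4$, and let $g\in\Res(\pi_1(X))$. Then there is a framed circle $\gamma'$ representing $\gamma g$ with $X_{\gamma'}\approx X_\gamma$.
\end{corollary}

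\begin{proof}
Take $H=S^1\times D^{n-1}$ to be a neighbourhood of $\gamma$, with $H_0$ a ball, and take $A=D^2\times S^{n-2}$.
\end{proof}

By a \emph{link} we will mean a finite collection of disjoint embedded oriented $2$-spheres with trivial normal bundles, each joined to the base point by a path. Surgery on a link needs no choice of framing, as $\pi_2\SO(n-2)=0$.

\begin{corollary}\label{spheres}
Let $\sigma=\sigma_1\sqcup\dots\sqcup\sigma_k$ be a link in a connected bordism $X$ of dimension $n\geq5$. Let $v$ be a one-component link, and let $g\in\Res(\pi_1(X))$. Then there is a link $\sigma'=\sigma_1'\sqcup\sigma_2\sqcup\dots\sqcup\sigma_k$ such that $\sigma_1'=\sigma_1+(1-g)v$ in $\pi_2(X)$ and $X_{\sigma'}\approx X_\sigma$.
\end{corollary}

\begin{proof}
By general position we may assume that $v$ misses $\sigma$. Let $b$ be a parallel copy of $v$ with the opposite orientation. Let $a$ be the result of tubing $\sigma_1$ to $v$ along the paths to the base point, avoiding the region $S^2\times I$ between $v$ and $b$. Tubing $v$ to $b$ along a short arc across this region gives the boundary of a $3$-ball. So if we tube $a$ to $b$ along the same arc, we get a link $(a\cs b)\sqcup\sigma_2\sqcup\dots\sqcup\sigma_k$ isotopic to $\sigma$.

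Let $H_0$ be a tubular neighbourhood of $a\sqcup b\sqcup\sigma_2\sqcup\dots\sqcup\sigma_k$, and let the handle be a neighbourhood of the short arc. Let $A$ be the result of surgery on $H$ along the link just described. The spheres have codimension at least three, so $\pi_1(E)=\pi_1(X)$. Inserting $g$ into the handle changes the class of $a\cs b$ from $(\sigma_1+v)-v$ to $(\sigma_1+v)-gv$, and Lemma~\ref{reroute} applies.
\end{proof}

To prove Theorem~\ref{thmx.sphere} it is now enough to find a manifold with two loops which agree in every finite quotient, such that surgery on one gives the sphere and surgery on the other gives a homology sphere with infinite fundamental group. We do this in the next section.

\section{From Baumslag's group to homology spheres}\label{sec.baumslag}

Write $x^y=y^{-1}xy$, and consider the word
\[r(a,t)=a^{(a^t)}a^{-2}.\]
Note that $r(a,1)=a^{-1}$. The group $\langle a,t\mid r(a,t)\rangle$ was introduced by Baumslag~\cite{Baumslag}. We assemble four copies of it in the way that Higman~\cite{Higman51} assembled four copies of $\langle a,b\mid a^b=a^2\rangle$. The two halves of the next proof are theirs.

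\begin{prop}\label{group}
Let
\[\Gamma=\langle x_1,x_2,x_3,x_4\mid r(x_2,x_1),\ r(x_3,x_2),\ r(x_4,x_3)\rangle\]
and let $Q$ be the quotient of $\Gamma$ by the normal closure of $r(x_1,x_4)$. Then
\begin{enumerate}[(1)]
\item $r(x_1,x_4)=x_1^{-1}g$ for some $g\in\Res(\Gamma)$;
\item $Q$ contains a free group of rank two.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $r(a,t)=1$ in a finite group. Then $a$ and $b=a^t$ have the same order $m$. Conjugating $a$ by $b^m$ shows that $m$ divides $2^m-1$. If $p$ were the least prime factor of $m$, then the order of $2$ modulo $p$ would divide both $m$ and $p-1$. It would therefore be $1$, which is impossible. So $m=1$. It follows that $x_4\in\Res(\Gamma)$, and (1) holds because $r(x_1,1)=x_1^{-1}$.

The group $B(a,t)=\langle a,t\mid r(a,t)\rangle$ is the HNN extension of $\langle a,b\mid a^b=a^2\rangle$ in which $t$ conjugates $a$ to $b$. Hence $\langle a\rangle$ and $\langle t\rangle$ are infinite cyclic and intersect trivially. By the normal form theorem for amalgamated products, $x_1$ and $x_3$ freely generate a free subgroup of each of
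\[B(x_2,x_1)*_{\langle x_2\rangle}B(x_3,x_2)\qquad\text{and}\qquad B(x_4,x_3)*_{\langle x_4\rangle}B(x_1,x_4).\]
The group $Q$ is the amalgam of these two groups along that subgroup, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx.sphere}]
Build an oriented $(n+1)$-manifold $W$ from a $0$-handle, four $1$-handles and three $2$-handles, following the presentation of $\Gamma$. Let $X=\partial W$. The dual handles have index at least $n-1\geq3$, so $\pi_1(X)=\Gamma$.

Let $\gamma\subset X$ be a framed circle which runs once over the first $1$-handle and over no other handle, and which represents $x_1^{-1}$. A $2$-handle attached along $\gamma$ cancels that $1$-handle. After the cancellation, the attaching circle for $r(x_2,x_1)$ represents $r(x_2,1)=x_2^{-1}$. Homotopic circles in an $n$-manifold are isotopic, so its $2$-handle cancels the second $1$-handle. The remaining two pairs cancel in the same way, leaving $D^{n+1}$. Thus $X_\gamma=S^n$.

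Apply Corollary~\ref{circles} to $X^\circ$, with the element $g$ from Proposition~\ref{group}. We obtain a framed circle $\gamma'$ representing $r(x_1,x_4)$ such that $\Sigma=X_{\gamma'}$ satisfies $\Sigma^\circ\approx D^n$. By Remark~\ref{conventions}(iii), $M\cs\Sigma\approx M$ for every non-empty bordism $M$.

The manifold $W$ has the homology of a circle, and $\gamma'$ generates $H_1(W)$. So attaching a $2$-handle along $\gamma'$ gives an acyclic manifold, and its boundary $\Sigma$ is a homology sphere. Finally $\pi_1(\Sigma)=Q$, which is infinite.
\end{proof}

\section{Homology cobordism}\label{sec.cobordism}

The manifold $\Sigma$ was designed to differ from the sphere by a single rerouted surgery. A general homology sphere comes with no such description. In this section we combine Corollaries~\ref{circles} and~\ref{spheres} to remove the fundamental group of any manifold of dimension at least five which has no non-trivial finite covers.

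\subsection*{Killing a perfect subgroup}
The first assertion below is a manifold form of the plus construction, and goes back to Kervaire~\cite{Kervaire}. Our task is to carry it out by moves which field theories do not see.

\begin{prop}\label{plus}
Let $M$ be a connected bordism of dimension $n\geq5$, and let $P$ be a finitely generated perfect subgroup of $G=\pi_1(M)$. Then $M$ is homology cobordant, relative to the boundary, to a bordism $M'$ with $\pi_1(M')\cong G/\langle\!\langle P\rangle\!\rangle$. If $P\leqslant\Res(G)$, then $M'$ may be chosen so that $M'\approx M$.
\end{prop}

\begin{proof}
Let $p_1,\dots,p_k$ generate $P$, and fix $p\in P$. We will prove the statement with $G/\langle\!\langle P\rangle\!\rangle$ replaced by
\[G_p=G/\langle\!\langle [p,p_1],\dots,[p,p_k]\rangle\!\rangle.\]
This suffices. The hypotheses on $P$ pass to its image in any quotient of $G$, so we can apply the construction with $p=p_1,\dots,p_k$ in turn. The effect is to kill the normal closure of $[P,P]=P$.

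\smallskip
\noindent\emph{Step 1: a model.}
Choose words $w_j$ in the commutator subgroup of the free group on $x_1,\dots,x_k$ such that $p_j=w_j(p_1,\dots,p_k)$. Let $L$ be the $2$-complex of the presentation $\langle x_1,\dots,x_k\mid x_1w_1^{-1},\dots,x_kw_k^{-1}\rangle$, and let $C$ be the $2$-skeleton of $L\times S^1$. If $t$ denotes the circle factor, then $C$ is $L\vee S^1$ with $2$-cells attached along the commutators $[t,x_i]$. Let $\tau_1,\dots,\tau_k\in\pi_2(C)$ be the attaching maps of the $3$-cells of $L\times S^1$.

Form $C^+$ by attaching a disc $D^2$ to $C$ along $t$. Each $[t,x_i]$ is null-homotopic in $L^{(1)}\vee D^2$, and this null-homotopy closes up the corresponding cell to a class $\varepsilon_i\in\pi_2(C^+)$. So $C^+$ is homotopy equivalent to the wedge of $L$ with $k$ spheres $\varepsilon_i$. The projection $C^+\to L$ sends each $\varepsilon_i$ into the graph $L^{(1)}$, and hence kills it. The kernel of $\pi_2(C^+)\to\pi_2(L)$ is therefore the free $\Z[\pi_1(L)]$-module on the $\varepsilon_i$.

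The projection extends over the $3$-cells, so $\tau_j$ lies in this kernel. Since $w_j$ is a product of commutators, $\tau_j$ is homologous to $\varepsilon_j$ when suitably oriented. It follows that
\begin{equation}\label{eq.model}
\tau_j=\varepsilon_j+\sum\pm(1-u)\,\varepsilon_i\quad\text{in }\pi_2(C^+),
\end{equation}
where the sum has finitely many terms, each with some index $i$ and some $u\in\pi_1(L)$.

\smallskip
\noindent\emph{Step 2: surgery on circles.}
Let $K$ be an unknotted $(n-2)$-sphere in a small ball in $M$, with tubular neighbourhood $\nu K$. Its exterior $E_K$ has fundamental group $G*\langle t\rangle$, where $t$ is a meridian, and
\[E_K\cup(S^1\times D^{n-1})=M\cs(S^1\times S^{n-1}).\]
Choose a map $\psi\colon L\vee S^1\to E_K$ sending $x_i$ to $p_i$ and $S^1$ to the meridian. Extend it to $L\vee D^2\to M$ using a meridian disc.

Represent the loops $\psi([t,x_i])$ by disjoint embedded circles $c_i\subset E_K$. The null-homotopies from Step 1 give discs $\Delta_i\subset M$ bounded by the $c_i$, and since $n\geq5$ we may take these to be embedded and disjoint. Frame $c_i$ using $\Delta_i$, and let $U$ be the result of surgery on $E_K$ along all the $c_i$. Then
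\[M_1=U\cup\nu K\cong M\cs k(S^2\times S^{n-2}).\]
The discs $\Delta_i$ close up to a link $\eta=\eta_1\sqcup\dots\sqcup\eta_k$ in $M_1$, consisting of the spheres $S^2\times\mathrm{pt}$, and $(M_1)_\eta=M$. Using the discs added in the surgery, $\psi$ extends to a map of pairs $(C^+,C)\to(M_1,U)$ which carries $\varepsilon_i$ to $\eta_i$.

\smallskip
\noindent\emph{Step 3: surgery on spheres.}
Represent the classes $\psi_*\tau_j$ by disjoint embedded spheres $\sigma_j\subset U$. By~\eqref{eq.model},
\begin{equation}\label{eq.link}
\sigma_j=\eta_j+\sum\pm(1-g)\,\eta_i\quad\text{in }\pi_2(M_1),
\end{equation}
where each $g$ lies in $P$. In particular $\sigma_j$ is homologous to $\eta_j$ in $M_1$. So its normal bundle has $w_2=0$ and is trivial, and its intersection number with the belt sphere of the surgery on $c_i$ is $\delta_{ij}$. Let $\sigma=\sigma_1\sqcup\dots\sqcup\sigma_k$.

\smallskip
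\noindent\textbf{Claim.} If $P\leqslant\Res(G)$, then the link $\sigma\subset U$ may be chosen to satisfy both~\eqref{eq.link} and $(M_1)_\sigma\approx M$.

\smallskip
\noindent\textbf{Proof of Claim.} Starting from $\eta$, apply Corollary~\ref{spheres} in $M_1$ once for each term of the sums in~\eqref{eq.link}, with $v$ a copy of $\pm\eta_i$. This gives a link $\sigma'\subset M_1$, homotopic to $\sigma$, with $(M_1)_{\sigma'}\approx(M_1)_\eta=M$. It remains to isotope $\sigma'$ off $K$, and hence into $U$.

If $n\geq6$, then $\sigma'$ is isotopic to $\sigma$ by general position. If $n=5$, a generic homotopy from $\sigma$ to $\sigma'$ is a sequence of isotopies and finitely many crossing changes. A crossing change pushes one sheet through another inside an arbitrarily small neighbourhood of an arc joining them. Suppose that the link before a crossing change can be moved off $K$ by an ambient isotopy. The isotopy carries the arc along, and the arc can then be moved off the $3$-sphere $K$ by general position. So the link after the crossing change can also be moved off $K$. The claim follows by induction.

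\smallskip
\noindent\emph{Step 4: changing the meridian.}
Let $X=U_\sigma\cup(S^1\times D^{n-1})$, and let $\gamma$ be the core of $S^1\times D^{n-1}$ with its product framing. Then $X_\gamma=(M_1)_\sigma$. Surgery on $2$-spheres does not change the fundamental group when $n\geq5$, so
\[\pi_1(X)=(G*\langle t\rangle)/\langle\!\langle[t,p_1],\dots,[t,p_k]\rangle\!\rangle,\]
and $\gamma$ represents $t$. Let $\gamma'$ be a framed circle representing $tp$, and put $M'=X_{\gamma'}$. Then $\pi_1(M')\cong G_p$. If $P\leqslant\Res(G)$, then $p\in\Res(\pi_1(X))$. In that case Corollary~\ref{circles} and the claim allow us to choose $\gamma'$ so that
\[M'\approx X_\gamma=(M_1)_\sigma\approx M.\]

Finally, we obtain a cobordism from $M$ to $M'$, relative to the boundary, by attaching handles to $M\times I$ as follows. First attach a $1$-handle, producing $M\cs(S^1\times S^{n-1})$. Then attach $2$-handles along the $c_i$, $3$-handles along the $\sigma_j$, and a last $2$-handle along $\gamma'$. By Step 3 the handles on $\sigma_j$ and $c_j$ cancel homologically. The last handle cancels the $1$-handle homologically, because $tp$ has exponent sum one in $t$. So this is a homology cobordism.
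\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx.cobordism}(1)]
A finitely generated group with no non-trivial finite quotient is perfect and equal to its finite residual. So Proposition~\ref{plus}, with $P=\pi_1(M_i)$, gives simply connected bordisms $M_i'\approx M_i$ homology cobordant to $M_i$, for $i=0,1$.

Let $W$ be a homology cobordism from $M_0'$ to $M_1'$ relative to the boundary. Then $\pi_1(W)$ is perfect. The first assertion of Proposition~\ref{plus}, applied in dimension $n+1$, gives a simply connected $W'$ with the same boundary as $W$ and with $H_*(W',M_i')\cong H_*(W,M_i')=0$. Thus $W'$ is a simply connected $h$-cobordism which is a product over the boundary. By the $h$-cobordism theorem~\cite{Smale}, $M_0'$ and $M_1'$ are diffeomorphic relative to the boundary. Hence $M_0\approx M_1$.
\end{proof}

\subsection*{Recognising the sphere}
For the converse direction we need some field theories. Let $T$ be a space with finitely many components and finitely many non-trivial homotopy groups, all finite. Quinn~\cite{Quinn} constructed a complex TQFT $Z_T$ in each dimension whose value on a closed manifold $M$ is
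\[Z_T(M)=\sum_{[f]\in[M,T]}\ \prod_{i\geq1}\bigl|\pi_i(\operatorname{Map}(M,T),f)\bigr|^{(-1)^i}.\]
The use of such theories to detect homology is as in~\cite{KT}.

\begin{proof}[Proof of Theorem~\ref{thmx.cobordism}(2)]
Suppose that $M\cs\Theta\approx S^n$. Summing with $\Theta$ changes neither homology nor fundamental group, so we may assume that $M\approx S^n$. For $T=K(\Z/p,j)$ we have
\[Z_T(M)=\prod_{i=0}^{j}|H^{j-i}(M;\Z/p)|^{(-1)^i}.\]
These numbers determine the orders of all the groups $H^j(M;\Z/p)$, for every prime $p$. So $M$ is a homology sphere. For a finite group $F$ and $T=K(F,1)$ we have $Z_T(M)=|\operatorname{Hom}(\pi_1(M),F)|/|F|$. So every homomorphism from $\pi_1(M)$ to a finite group is trivial.

Conversely, let $M$ be a homology sphere whose fundamental group has no non-trivial finite quotient. By Proposition~\ref{plus} it is homology cobordant to a homotopy sphere. Let $\Theta$ be the inverse of that homotopy sphere under connected sum~\cite{KM}. Then $M\cs\Theta$ is homology cobordant to $S^n$, and part (1) gives $M\cs\Theta\approx S^n$.
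\end{proof}

\begin{remark}
For $n=5,6,12$ there are no exotic spheres~\cite{KM}. In these dimensions $M\approx S^n$ if and only if $M$ is a homology sphere with no non-trivial finite covers. For $n=7,11$ every homotopy sphere bounds a parallelisable manifold~\cite{KM}, and such a sphere is not detected by any TQFT over a field~\cite{GRW}. So the same criterion holds in these two dimensions for TQFTs over fields.
\end{remark}

\begin{corollary}
Let $n\geq5$. A group $G$ is the fundamental group of a closed manifold $M\approx S^n$ if and only if $G$ is finitely presented, $H_2(G;\Z)=0$, and $G$ has no non-trivial finite quotient.
\end{corollary}

\begin{proof}
Kervaire~\cite{Kervaire} proved that, for $n\geq5$, the fundamental groups of homology $n$-spheres are exactly the finitely presented groups with $H_1=H_2=0$. A finitely generated group with no non-trivial finite quotient has $H_1=0$. Now apply Theorem~\ref{thmx.cobordism}(2).
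\end{proof}

\begin{remark}
Thompson's group $V$ is finitely presented, infinite and simple~\cite{Higman74}, and it is acyclic~\cite{SW}. So in every dimension $n\geq5$ there is a manifold $M\approx S^n$ with fundamental group $V$. Its fundamental group contains every finite group.
\end{remark}

\subsection*{Dimension four?}
The proof of Proposition~\ref{plus} puts discs and $2$-spheres in general position, and so it breaks down when $n=4$. We do not know the answer to the following question, which includes the case of homotopy $4$-spheres.

\begin{quest}
Let $M$ be a smooth homology $4$-sphere whose fundamental group has no non-trivial finite quotient. Is $M\approx S^4$?
\end{quest}

\section{The simply connected case}\label{sec.simply}

The examples so far are told apart by their fundamental groups. In this section we prove Theorem~\ref{thmx.simply} by applying Lemma~\ref{continuity} to a group of cup product forms. In place of the finite residual we use two lattices which are isomorphic modulo every integer. Funar~\cite{Funar} used locally conjugate matrices in a similar spirit, to find torus bundles on which the invariants coming from fusion categories agree.

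Let $\Lambda=\Z^{10}$, and let $\mathcal L$ be the finitely generated abelian group of symmetric trilinear forms $\mu\colon\Lambda^3\to6\Z$. Wall~\cite[Theorem~5]{Wall} classified closed simply connected spin $6$-manifolds with torsion-free homology, up to oriented diffeomorphism. The invariants are $b_3$, the cup product form $\mu$ on $H^2$, and the linear form $p_1$ on $H^2$. They can be prescribed subject only to the conditions that $b_3$ is even and
\[\mu(x,x,y)\equiv\mu(x,y,y)\pmod 2,\qquad p_1(x)\equiv4\mu(x,x,x)\pmod{24}.\]
So for each $\mu\in\mathcal L$ there is a unique such manifold $M_\mu$ with $H^2(M_\mu)=\Lambda$, cup product form $\mu$, and $b_3=0$, $p_1=0$.

\begin{prop}\label{cubic}
Let $\mu,\mu'\in\mathcal L$. Suppose that for every $m\geq1$ the coset $\mu+m\mathcal L$ contains a form isomorphic to $\mu'$. Then $M_\mu^\circ\approx M_{\mu'}^\circ$.
\end{prop}

\begin{proof}
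Let $H$ be the boundary connected sum of ten copies of $S^2\times D^4$, and identify $H^2(H)$ with $\Lambda$. Since $M_\lambda$ is simply connected and spin, it contains two disjoint copies of $H$, one with each orientation, whose inclusions induce the identity of $\Lambda$. The complement of their interiors is a bordism $T_\lambda\colon\partial H\to\partial H$.

Suppose that we remove one such copy of $H$ from $M_\lambda$ and an oppositely oriented one from $M_{\lambda'}$, and glue to obtain a closed manifold $M$. We check that $M\cong M_{\lambda+\lambda'}$. Attaching $H\times I$ to $(M_\lambda\sqcup M_{\lambda'})\times I$ gives a cobordism $W$ from $M_\lambda\sqcup M_{\lambda'}$ to $M$. It is homotopy equivalent to $M_\lambda\cup_HM_{\lambda'}$. So $W$ is simply connected, and the inclusions of $M_\lambda$ and $M_{\lambda'}$ are isomorphisms on $H_2$. In particular $W$ is spin. Seen from $M$, the cobordism has handles of index $4$ and $6$ only. So $M$ is simply connected and spin, with torsion-free homology and $H^2(M)=\Lambda$. Its Euler characteristic is $22+22-2\cdot11=22$, whence $b_3(M)=0$. Finally $[M]=[M_\lambda]+[M_{\lambda'}]$ in $H_6(W)$, so the cup product forms and the forms $p_1$ add.

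By induction, capping off both ends of $T_{\lambda_1}\circ\dots\circ T_{\lambda_r}$ with copies of $H$ gives $M_{\lambda_1+\dots+\lambda_r}$. Remove a ball from the final cap, and let $S$ consist of a basis of $\mathcal L$ and its negatives. Then Lemma~\ref{continuity} applies with $G=\mathcal L$ and $X(\lambda)=M_\lambda^\circ$. Every finite index subgroup of $\mathcal L$ contains some $m\mathcal L$. So if a field theory distinguished $M_\mu^\circ$ from $M_{\mu'}^\circ$, there would be an $m$ such that $M_\lambda^\circ\neq M_{\mu'}^\circ$ for all $\lambda\in\mu+m\mathcal L$. This contradicts the hypothesis, since isomorphic forms give diffeomorphic manifolds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx.simply}]
Let $q$ and $q'$ be the positive definite unimodular forms $9\langle1\rangle$ and $E_8\oplus\langle1\rangle$ on $\Z^9$. They are not isomorphic, having respectively $18$ and $2$ vectors of norm one. They are isomorphic over the $p$-adic integers for every prime $p$; see~\cite[Chapter~15]{CS}. A $p$-adic isomorphism has determinant $\pm1$, and since the rank is odd we can change its sign to make the determinant $1$. The reduction $\SL_9(\Z)\to\SL_9(\Z/m)$ is surjective. So by the Chinese remainder theorem, for every $m$ there is a form isomorphic to $q'$ and congruent to $q$ modulo $m$.

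Write elements of $\Lambda$ as pairs $(x,z)\in\Z^9\oplus\Z$, and define $\mu\in\mathcal L$ by
\[\mu\bigl((x_1,z_1),(x_2,z_2),(x_3,z_3)\bigr)=6\bigl(z_1q(x_2,x_3)+z_2q(x_1,x_3)+z_3q(x_1,x_2)\bigr).\]
Define $\mu'$ from $q'$ in the same way. Proposition~\ref{cubic} gives $M_\mu^\circ\approx M_{\mu'}^\circ$. If $n=6$ let $N=M_\mu$, and if $n\geq7$ let
\[N=\partial(M_\mu^\circ\times D^{n-5})=(M_\mu^\circ\times S^{n-6})\cup(S^5\times D^{n-5}).\]
Define $N'$ similarly from $\mu'$. Both manifolds are simply connected, and $N\approx N'$ by Remark~\ref{conventions}(iii).

It remains to recover $q$ from the cohomology ring of $N$. For $n\geq7$ the projection $N\to M_\mu^\circ$ has a section, so it is injective on cohomology. It is an isomorphism on $H^2$, by Lefschetz duality for $M_\mu^\circ\times D^{n-5}$. Consider the space of rational quadratic forms on $H^2(N)=\Lambda$ of the shape $u\mapsto\varphi(u^2)$, where $\varphi\colon H^4(N;\Q)\to\Q$ is linear. For every $n\geq6$ these are the forms $u\mapsto\mu(w,u,u)$ with $w\in\Lambda\otimes\Q$. Explicitly, they are
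\[(x,z)\mapsto c\,q(x,x)+z\,\ell(x),\]
with $c\in\Q$ and $\ell$ an arbitrary rational linear form. Such a form has rank at most two exactly when $c=0$, and $z=0$ is the only hyperplane on which all the forms with $c=0$ vanish. Restricting our space of forms to this hyperplane gives the lattice $\Z^9$ together with the line $\Q q$.

A homotopy equivalence $N\simeq N'$ would therefore make $q'$ isomorphic to a rational multiple of $q$. Both forms are positive definite and unimodular, so the multiple would be $1$. This is a contradiction.
\end{proof}

\end{document}
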